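\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\mul}{\mathsf{m}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbf{T}}
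\newcommand{\UU}{\mathbf{U}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}

\title{Sparse Characteristic Polynomials and Local Smith Forms\\ in Near-Quadratic Time and Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Monte Carlo algorithm for the characteristic polynomial of an arbitrary $n\times n$ matrix $\A$ that is accessed through matrix-vector products. Over a field of characteristic zero or greater than $n$, it uses $O(n\log n/\log\log n)$ products, $O(n^2\log^2 n)$ further field operations, and storage for $O(n)$ field elements. Over every finite field, the same bounds hold up to logarithmic factors. For a matrix with $\nnz\ge n$ nonzero entries, the time is $\Ot(n\cdot\nnz)$. For these fields, this resolves Kaltofen's black-box characteristic polynomial problem (2000) up to logarithmic factors.

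The same method, run over the integers, solves arbitrary sparse linear systems modulo any integer $m$ in $\Ot(n\cdot\nnz\cdot\log m)$ bit operations. It also computes the Smith form modulo a prime power $p^e$ in $\Ot(n\cdot\nnz\cdot e^2\log p)$ bit operations. Both algorithms use linear space.
\end{abstract}

\section{Introduction}

A sparse matrix that fits in memory often has triangular factors that do not. Exact linear algebra avoids this fill-in by treating an $n\times n$ matrix $\A$ as a \emph{black box} that maps $\vv$ to $\A\vv$. Wiedemann~\cite{Wie86} showed that $O(n)$ such products, $O(n^2)$ further field operations and $O(n)$ stored elements suffice to find the minimal polynomial. With random preconditioners, linear systems, ranks and determinants over a field have nearly the same cost~\cite{Wie86,KS91,CEK02}.

The characteristic polynomial is missing from this list. The minimal polynomial reveals the eigenvalues but not their multiplicities, and the usual preconditioners destroy the spectrum. Kaltofen~\cite[Open Problem 3]{Kal00} asked whether the characteristic polynomial can be computed with the resources of Wiedemann's algorithm. In 2023, Villard~\cite{Vil23} recorded that computing it in essentially the same time as the minimal polynomial was still open. The best previous small-space algorithm that we know takes $\Ot(n^{1.5})$ products and $\Ot(n^{2.5})$ operations in the worst case~\cite{Vil00}. Dense methods take matrix multiplication time, now $n^{9/4+o(1)}$~\cite{Ope26,ABZ26}, and quadratic space.

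A similar obstacle appears over the rings $\Z/p^e\Z$. There the analogue of the rank is the Smith form, which records how often each of $1,p,\dots,p^{e-1}$ occurs as an invariant factor. Elsheikh, Giesbrecht, Novocin and Saunders~\cite{EGNS12} gave a black-box algorithm that is efficient when few invariant factors are nontrivial. For general sparse matrices, Giesbrecht~\cite{Gie26} only recently went below matrix multiplication time for the modulus $p^2$. In both problems the possible factors are known and the difficulty is to count them.
\begin{center}
\textit{Can multiplicities be computed as cheaply as a minimal polynomial?}
\end{center}

We show that, up to logarithmic factors, they can. Our starting point is the linear-space rational solver of Liu, Nguyen and Yang~\cite{LNY25}. They run Dixon's lifting~\cite{Dix82} as a stream. The state is a compressed carry, and each digit of the solution is folded into a short summary and then discarded. We apply such streamed lifting, over $F[z]$ and over $\Z$, to a random perturbation of the input. The perturbation leaves a congruence for the determinant intact, and the multiplicities can be read from this congruence.

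\subsection{Our Contributions}

All algorithms below are Monte Carlo and succeed with high probability on every input.

\begin{theorem}[Characteristic polynomial, Theorem~\ref{thm:char}, Informal]
Let $F$ have characteristic zero or greater than $n$. The characteristic polynomial of a black-box matrix $\A\in F^{n\times n}$ can be computed with $O(n\log n/\log\log n)$ products, $O(n^2\log^2n)$ further field operations, and storage for $O(n)$ field elements. Over any finite field $\F_q$, it can be computed with $\Ot(n)$ products, $\Ot(n^2\log q)$ further operations, and storage for $\Ot(n)$ field elements.
\end{theorem}

There is no assumption on the Jordan structure, and we use neither fast matrix multiplication nor products with $\A^\top$. For $\nnz=O(n)$, the exponent of the running time drops to $2$, from $2.5$ in small space and from $2.25$ for dense methods.

The theorem falls short of the most literal reading of Kaltofen's question in two ways. The number of products is not $O(n)$, and infinite fields of positive characteristic at most $n$ are not covered.

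\begin{theorem}[Linear algebra modulo $m$, Theorem~\ref{thm:mod}, Informal]
For any integer $m\ge2$, one can solve $\A\xx\equiv\bb\pmod m$, or report that it has no solution, in $\Ot(n\cdot\nnz\cdot\log m)$ bit operations. For $m=p^e$, the Smith form of $\A$ over $\Z/m\Z$ can be computed in $\Ot(n\cdot\nnz\cdot e^2\log p)$ bit operations. Both tasks need $O(n\log(nm))$ bits of working space.
\end{theorem}

The matrix may be singular modulo the primes dividing $m$, and the solver does not factor $m$. For fixed $e$, working modulo $p^e$ thus costs the same as Wiedemann's algorithm modulo $p$, up to logarithmic factors.

\subsection{Related Work}

\paragraph{Characteristic polynomials.}
Villard~\cite{Vil00} obtains one invariant factor from the minimal polynomial of a random low-rank perturbation of $\A$. A binary search then finds the Frobenius form with $O(\mu n\log n)$ products, where $\mu=O(\sqrt n)$ is the number of distinct invariant factors. Our perturbations are polynomial versions of his. Eberly~\cite{Ebe00} uses $O(n)$ products and $O(kn^2)$ operations for a matrix with $k$ nontrivial invariant factors. Block Krylov methods~\cite{KV04} trade space for time, but we know of no version that reaches exponent $2$ in the worst case unless matrix multiplication does. For dense matrices, see~\cite{NP21}.

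Dumas, Pernet and Saunders~\cite{DPS09} proposed finding the multiplicities from discrete logarithms of values of the characteristic polynomial. Each of their equations costs one black-box determinant. We use their idea in small characteristic, but we obtain a whole batch of equations from one lifting.

\paragraph{Smith forms.}
Sparse integer Smith forms are studied in~\cite{Gie01,DSV01}. Over $F[z]/(f^e)$, the problem reduces to ranks over $F$~\cite{EGNS12}. That reduction does not apply to $\Z/p^e\Z$, which is not a vector space. The closest earlier results for this ring are~\cite{EGNS12,Gie26}, described above.

\paragraph{Lifting.}
Besides the compressed carry, we take from~\cite{LNY25} the step of multiplying the right-hand side by a long common denominator, so that lifting produces the digits of an integer vector. Kelner~\cite{Kel26} solves real linear systems approximately by passing to a nearby matrix that is the identity modulo the lifting base. We use his device with ``nearby'' replaced by ``congruent modulo $m$.''

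\paragraph{Random perturbations.}
Recovering a determinant from the denominator of a random solution is a standard technique~\cite{ABM99,EGV00}. Eberly, Giesbrecht and Villard~\cite{EGV00} also use random perturbations to control invariant factors, and Giesbrecht~\cite{Gie97} obtains integer solutions from random rational ones. Our Lemma~\ref{lem:spec} follows the variable-by-variable argument of the Ekedahl--Poonen sieve~\cite{Poo03}.

\subsection{Paper Organization}
Section~\ref{sec:over} outlines the ideas and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:pert} proves two lemmas on random perturbations. Section~\ref{sec:char} treats characteristic polynomials and Section~\ref{sec:mod} treats matrices modulo $m$. Section~\ref{sec:app} gives two applications.

\section{Technical Overview}\label{sec:over}

Let $\M$ be a nonsingular matrix over $F[z]$ or $\Z$. Lifting a random projection of $\M^{-1}$ yields $\den(\M)$, the least common denominator of the entries of $\M^{-1}$. It does not yield the cofactor $\det(\M)/\den(\M)$, which is where the multiplicities lie. Our plan is to confine this cofactor to a short known list of primes, and to solve for the exponents using a congruence.

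\subsection{Characteristic Polynomials}

It suffices to find $\Delta(z)=\det(\I-z\A)$. A useful example is a diagonalizable matrix with about $\sqrt n$ distinct eigenvalues, whose multiplicities are all different and of order $\sqrt n$.

\paragraph{The first attempt: a perturbation of low rank.}
Adding a random matrix of rank $K$ to $\A$ removes exactly the eigenvalues of geometric multiplicity at most $K$. One run of Wiedemann's algorithm therefore tests one threshold. The example needs about $\sqrt n$ runs.

\paragraph{The second attempt: a perturbation of high order.}
If there are $r$ distinct eigenvalues, their multiplicities are determined by $r$ power sums, and hence by $\Delta\bmod z^{r+1}$. This residue does not change if we pass to
\[
\M=\I-z\A-z^{r+1}\E .
\]
For a random $\E$ we expect $\den(\M)=\det(\M)$, so lifting reveals the residue. However, $\det(\M)$ now has degree about $nr$, and the carry has about $nr$ entries.

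\paragraph{Our approach: trading rank against order.}
We give $\E$ rank $K\approx 2n/r$. Then $\det(\M)$ has degree $O(n+Kr)=O(n)$. The delayed part of the carry lies in the column space of $\E$, so it also fits in $O(n)$ field elements. The cofactor is no longer trivial. But it involves only eigenvalues of geometric multiplicity greater than $K$, and these are already among the $r$ unknowns. The $r$ equations therefore still determine the multiplicities of all other eigenvalues. Fewer than $r/2$ eigenvalues remain, and we repeat with a larger rank and a smaller order.

\paragraph{Small characteristic.}
Power sums determine multiplicities only modulo the characteristic. Over a finite field we instead let the perturbation vanish at random points, and take power residue symbols there. The resulting linear system is dense, but its matrix can be applied to a vector in near-linear time. It can therefore be solved by Wiedemann's algorithm.

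\subsection{Linear Algebra Modulo $m$}

We build a random integer matrix $\M$ that is a unit multiple of $\A$ modulo $m$ and is scalar modulo an auxiliary base $Q$. A lifting step in base $Q$ then costs one product with $\M$. With noticeable probability, the rational vector $\M^{-1}\bb$ can be reduced modulo $m$, which solves the system.

For $m=p^e$, the cofactor of $\M$ is likely to be $\pm p^k$, where $k$ measures the kernel of $\A$ modulo $m$. Because $\M$ is scalar modulo $Q$, we know $\det(\M)\bmod Q$ in advance. This determines $k$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Matrices and vectors are written in bold. The \emph{corank} of a square matrix is the dimension of its kernel. We write $\overline F$ for an algebraic closure of $F$, and $\nnz\ge n$ for a bound on the number of nonzero entries of $\A$. The notation $\Ot$ hides powers of $\log n$ and, when a modulus $m$ is present, of $\log\log m$. We assume that $n$ exceeds a suitable constant. Smaller matrices, and rectangular matrices modulo $m$, can be padded with zeros.

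\subsection{Computational Models}
The input is read-only and does not count toward the space.

Over a field we count products with $\A$, other field operations, and stored field elements. A product with a vector over an extension of degree $k$ costs $k$ products over $F$. Random elements are drawn uniformly from a finite set $S\subseteq F$ of a size that we specify. Polynomials of degree $n$ can be multiplied with $\mul(n)=O(n\log n\log\log n)$ operations in linear space~\cite{CK91}.

Over $\Z$ we count bit operations and bits. Multiplication, division, gcd and rational reconstruction take quasi-linear time and linear space. We refer to~\cite{GG13} for standard integer and polynomial arithmetic.

\subsection{Denominators}
Let $\M$ be a nonsingular matrix over a principal ideal domain, with invariant factors $s_1\mid s_2\mid\dots\mid s_n$. Up to units, $\det(\M)=\prod_i s_i$ and $\den(\M)=s_n$. The corank of $\M$ modulo a prime $\pi$ is the number of $s_i$ divisible by $\pi$. This gives the following fact.

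\begin{fact}\label{fact:den}
A prime $\pi$ divides $\den(\M)$ if and only if $\M$ has corank at least $1$ modulo $\pi$. It divides $\det(\M)/\den(\M)$ if and only if this corank is at least $2$.
\end{fact}

Over $\Z$ we take $\den(\M)>0$. Over $F[z]$ we will always have $\M(0)=\I$, and we normalize $\den(\M)$ to have constant term $1$. It does not change when $F$ is extended.

\subsection{Finite Fields}

\begin{fact}[\cite{Wie86}]\label{fact:wied}
An invertible $k\times k$ black-box linear system over a finite field can be solved, with failure probability $\delta$, using $\Ot(k\log(1/\delta))$ products, $\Ot(k^2\log(1/\delta))$ further operations and $O(k)$ stored elements.
\end{fact}

\begin{fact}[{Cantor--Zassenhaus, \cite[Chapter 14]{GG13}}]\label{fact:factor}
A polynomial of degree $n$ over $\F_q$ can be factored with an expected $\Ot(n^2\log q)$ field operations and $\Ot(n)$ stored elements.
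\end{fact}

\begin{fact}[{Weil, \cite[Theorem 5.41]{LN97}}]\label{fact:weil}
Let $\psi$ be a multiplicative character of order $\ell>1$ of a finite field $L$, with $\psi(0)=0$. Suppose $h\in L[z]$ has at most $n$ distinct roots in $\overline L$ and is not a constant multiple of an $\ell$-th power. Then $|\sum_{\beta\in L}\psi(h(\beta))|\le n\sqrt{|L|}$.
\end{fact}

\section{Random Perturbations}\label{sec:pert}

The first lemma supplies low-rank factors that can be applied quickly. It is a standard type of preconditioner~\cite{KS91,CEK02}. Let $\gamma\in F$ be nonzero with $1,\gamma,\dots,\gamma^{n-1}$ distinct. All but at most $n^2$ elements of $F$ qualify. For $k\le n$, put $\W_k=(\gamma^{ij})_{0\le i<n,\;0\le j<k}$.

\begin{lemma}\label{lem:proj}
A product with $\W_k$ or $\W_k^\top$ takes $O(\mul(n))$ operations and $O(n)$ space. Let $\PP$ be a matrix over $\overline F$ with $n$ columns and rank at least $k$. If $\D$ is diagonal with independent uniform entries from $S$, then $\PP\D\W_k$ has rank $k$ with probability at least $1-k/|S|$.
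\end{lemma}

\begin{proof}
Since $ij=\binom{i+j}2-\binom i2-\binom j2$, the matrix $\W_k$ is a Hankel matrix scaled on both sides by diagonal matrices. Applying it takes one polynomial multiplication.

For the rank, keep $k$ independent rows of $\PP$. The Cauchy--Binet formula gives
\[
\det(\PP\D\W_k)=\sum_{|J|=k}\det(\PP_{*,J})\,\det((\W_k)_{J,*})\prod_{j\in J}\D_{jj}.
\]
Every minor of $\W_k$ here is a nonzero Vandermonde determinant, and some minor of $\PP$ is nonzero. So the sum is a nonzero polynomial of degree $k$ in the entries of $\D$, and the Schwartz--Zippel lemma applies.
\end{proof}

The second lemma controls the corank at all primes at once, including the primes that the random choice itself introduces into the determinant.

\begin{lemma}\label{lem:spec}
Let $\mathcal R$ be a principal ideal domain. Let $\M(X)=\M_0+\sum_{j=1}^K X_j\E_j$, where $\M_0,\E_j\in\mathcal R^{n\times n}$ and each $\E_j$ has rank at most one. Let $S\subseteq\mathcal R$ be finite and let $\mathcal P$ be a set of primes. Assume the following.
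\begin{itemize}
\item For all $\dd\in(S\cup\{0\})^K$, $\det\M(\dd)$ is nonzero and has at most $N$ distinct prime factors.
\item No residue class modulo a prime in $\mathcal P$ contains more than $\eta|S|$ elements of $S$.
\end{itemize}
Let $c(\pi)$ be the corank of $\M(X)$ over the field $(\mathcal R/\pi)(X_1,\dots,X_K)$. For uniform $\dd\in S^K$, with probability at least $1-2KN\eta$, the following holds for all $\pi\in\mathcal P$. The corank of $\M(\dd)$ modulo $\pi$ is at most $\max\{1,c(\pi)\}$, and it equals $c(\pi)$ if $\pi\mid\det\M_0$.
\end{lemma}

\begin{proof}
Substitute one variable at a time. Let $\M^{(j)}=\M(d_1,\dots,d_j,X_{j+1},\dots,X_K)$, and let $c_j(\pi)$ be its corank modulo $\pi$. The matrix $\M^{(j)}$ is a specialization of $\M^{(j-1)}$, and their difference has rank at most one. Hence
\[
c_{j-1}(\pi)\le c_j(\pi)\le c_{j-1}(\pi)+1 .
\]
Fix $d_1,\dots,d_{j-1}$ and $\pi\in\mathcal P$. Choose a nonzero minor of $\M^{(j-1)}\bmod\pi$ of the largest possible size. It has degree at most one in $X_j$, so it vanishes for at most one residue class of $d_j$. Thus $c_j(\pi)>c_{j-1}(\pi)$ has probability at most $\eta$.

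At step $j$, take a union bound over the at most $2N$ primes of $\mathcal P$ that divide
\[
\det\M_0\cdot\det\M(d_1,\dots,d_{j-1},0,\dots,0).
\]
Every other prime of $\mathcal P$ has $c_{j-1}(\pi)=0$. So, except with probability $2KN\eta$, a corank can only ever rise from $0$ to $1$, and it never rises at a prime dividing $\det\M_0$.
\end{proof}

\section{Characteristic Polynomials in Linear Space}\label{sec:char}

\begin{theorem}\label{thm:char}
Fix $c>0$. Given matrix-vector access to $\A\in F^{n\times n}$, one can compute $\det(x\I-\A)$ with probability at least $1-n^{-c}$ within the following bounds.
\begin{enumerate}
\item If $F$ has characteristic zero or greater than $n$: $O(n\log n/\log\log n)$ products, $O(n^2\log^2n)$ further field operations, and $O(n)$ stored field elements.
\item If $F=\F_q$ is any finite field: $\Ot(n)$ products, $\Ot(n^2\log q)$ further field and bit operations, and $\Ot(n)$ stored field elements and bits.
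\end{enumerate}
\end{theorem}

Put $\Delta(z)=\det(\I-z\A)$, so that $\Delta(0)=1$ and $\det(x\I-\A)=x^n\Delta(1/x)$. For $\alpha\in\overline F$, let $a(\alpha)$ be its multiplicity as a root of $\Delta$, and let $g(\alpha)$ be the corank of $\I-\alpha\A$. Define
\[
Z_K=\{\alpha\in\overline F: g(\alpha)>K\}.
\]
Then $Z_0$ is the set of roots of $\Delta$. Eigenspaces of distinct eigenvalues are independent, so
\begin{equation}\label{eq:sum}
\sum_\alpha g(\alpha)\le n .
\end{equation}

\subsection{Lifting a Delayed Perturbation}

\begin{lemma}\label{lem:perturb}
Let $F$ be any field and let $1\le K\le n$. Let $w\in F[z]$ be a nonzero polynomial, coprime to $\Delta$, with $w(0)=0$. Put $N=n+K\deg w$. There is an algorithm \textsc{Perturb}$(\A,K,w)$ that, with probability at least $1-7nN/|S|$, returns $\sigma\in F[z]$ with $\sigma(0)=1$ and $\deg\sigma\le N$ such that:
\begin{enumerate}
\item[(i)] the set of common roots of $\sigma$ and $\Delta$ is $Z_K$;
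\item[(ii)] $\Delta\equiv\sigma\varphi\pmod w$ for some $\varphi\in F[z]$ with $\varphi(0)=1$ whose roots all lie in $Z_K$.
\end{enumerate}
It uses $O(N)$ products, $O(N\mul(n)+N^2)$ further operations and $O(N)$ space.
\end{lemma}

\begin{proof}
Draw $\gamma$, two diagonal matrices $\D_1,\D_2$, and a vector $\dd$ of length $K$, all with entries from $S$. Put
\[
\UU=\D_1\W_K,\qquad \V=\W_K^\top\D_2,\qquad \M(X)=\I-z\A-w(z)\,\UU\diag(X)\V .
\]
The algorithm returns $\sigma=\den(\M)$, where $\M=\M(\dd)$. The perturbation has rank at most $K$, so every minor of $\M(X)$ has degree at most $N$ in $z$. The determinant has constant term $1$.

\paragraph{Correctness.}
We first show that, for all $\alpha\in\overline F$, the corank of $\M(X)$ at $z=\alpha$ over $\overline F(X)$ is $\max\{0,g(\alpha)-K\}$. It cannot be smaller, again by the rank of the perturbation. If $\alpha\notin Z_0$, the substitution $X=0$ shows equality.

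Let $\alpha\in Z_0$ and $k=\min\{g(\alpha),K\}$. Let $\UU_k$ be the first $k$ columns of $\UU$, and $\V_k$ the first $k$ rows of $\V$. Write $\I-\alpha\A=\B_1\B_2$ with inner dimension $n-g(\alpha)$. Apply Lemma~\ref{lem:proj} to a basis of the left kernel and to a basis of the right kernel of $\I-\alpha\A$. Except with probability $2k/|S|$, the columns of $\UU_k$ are independent modulo the column space of $\B_1$, and the rows of $\V_k$ are independent modulo the row space of $\B_2$. Since $w(\alpha)\ne0$, the matrix
\[
\I-\alpha\A-w(\alpha)\UU_k\V_k=\begin{pmatrix}\B_1&-w(\alpha)\UU_k\end{pmatrix}\begin{pmatrix}\B_2\\ \V_k\end{pmatrix}
\]
then has rank $n-g(\alpha)+k$. It is a specialization of $\M(X)$, which proves the claim. By \eqref{eq:sum}, the total failure probability over $\alpha\in Z_0$ is at most $2n/|S|$.

Now apply Lemma~\ref{lem:spec} over $\overline F[z]$, with all primes and $\eta=1/|S|$. Except with probability $2KN/|S|$, the corank of $\M$ is $\max\{0,g(\alpha)-K\}$ at each $\alpha\in Z_0$, and is at most $1$ elsewhere. Fact~\ref{fact:den} gives (i). It also shows that all roots of $\varphi=\det(\M)/\sigma$ lie in $Z_K$. Since $\M\equiv\I-z\A\pmod w$, we obtain (ii).

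\paragraph{Computing the denominator.}
Draw $\hh,\bb\in S^n$. Write $w=\sum_{j=1}^t w_jz^j$ and $\M^{-1}\bb=\sum_{i\ge0}\yy_iz^i$. Put $\cc_i=\diag(\dd)\V\yy_i\in F^K$, with $\cc_i=\mathbf 0$ for $i<0$. Comparing coefficients gives
\[
\yy_0=\bb,\qquad \yy_i=\A\yy_{i-1}+\UU\sum_{j=1}^t w_j\cc_{i-j}\quad(i\ge1).
\]
The carry consists of $\yy_{i-1}$ and the last $t$ vectors $\cc_j$, which is $n+Kt=N$ field elements. Of the earlier digits we keep only the scalars $\hh^\top\yy_i$.

The rational function $\hh^\top\M^{-1}\bb$ has numerator and denominator of degree at most $N$. Pad\'e approximation recovers it in lowest terms from its first $2N+1$ coefficients. By the minimality of $\sigma$, the polynomial matrix $\sigma\M^{-1}$ is nonzero at each root of $\sigma$. So $\hh^\top(\sigma\M^{-1})\bb$ vanishes at a given root with probability at most $2/|S|$. If it vanishes at none, the reduced denominator is $\sigma$.

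\paragraph{Success probability and cost.}
Including the choice of $\gamma$, the failure probability is at most $(n^2+2n+2KN+2N)/|S|\le7nN/|S|$. Each of the $2N$ lifting steps takes one product and $O(\mul(n)+Kt)$ operations. Pad\'e approximation by the classical Euclidean algorithm takes $O(N^2)$ operations and $O(N)$ space.
\end{proof}

With no perturbation, the same lifting is Wiedemann's algorithm. It computes $\den(\I-z\A)$, whose set of roots is $Z_0$, with failure probability at most $2n/|S|$.

\subsection{Characteristic Zero or Greater than $n$}\label{sec:large}

We prove the first part of Theorem~\ref{thm:char}. Take $|S|\ge n^{c+3}$. If $F$ is too small for this, it is finite with more than $n$ elements, and an extension of constant degree suffices. In Algorithm~\ref{alg:char}, a prime mark denotes the derivative in $z$.

\begin{algorithm}[ht]
\caption{\textsc{CharPoly}}\label{alg:char}
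\KwIn{Matrix-vector access to $\A\in F^{n\times n}$, where $F$ has characteristic $0$ or greater than $n$}
\KwOut{$\det(x\I-\A)$}
$\rho\gets$ the squarefree part of $\den(\I-z\A)$\;
$\Lambda\gets0\in F[z]/(z^n)$\;
\While{$\deg\rho>0$}{
  $r\gets\deg\rho$, \quad $K\gets\min\{n,\lceil2n/r\rceil\}$\;
  $\sigma\gets\textsc{Perturb}(\A,K,z^{r+1})$\;
  $\rho_1\gets\gcd(\rho,\sigma)$, \quad $\rho_0\gets\rho/\rho_1$\;
  $h\gets\rho\cdot(\sigma'/\sigma-\Lambda)\bmod z^r$\;
  $h_0\gets h\rho_1^{-1}\bmod\rho_0$\;
  $\Lambda\gets\Lambda+h_0/\rho_0$, \quad $\rho\gets\rho_1$\;
}
Solve $\Delta'\equiv\Lambda\Delta\pmod{z^n}$ with $\Delta(0)=1$ and $\deg\Delta\le n$\;
\Return $x^n\Delta(1/x)$\;
\end{algorithm}

\paragraph{Correctness of \textsc{CharPoly}.}
Assume that all randomized subroutines succeed.

\begin{lemma}
At each test of the loop condition, let $K_0$ be the last value of $K$, with $K_0=0$ initially. Then $\rho$ is squarefree with set of roots $Z_{K_0}$, and
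\[
\Lambda\equiv\sum_{\alpha\in Z_0\setminus Z_{K_0}}\frac{a(\alpha)}{z-\alpha}\pmod{z^n}.
\]
\end{lemma}

\begin{proof}
The statement holds initially. Consider one round. Since $r$ never increases, we have $K\ge K_0$ and $Z_K\subseteq Z_{K_0}$. By Lemma~\ref{lem:perturb}(i), the roots of $\rho_1$ form $Z_K$, and those of $\rho_0$ form $Z_{K_0}\setminus Z_K$.

Let $b(\alpha)$ be the multiplicity of $\alpha$ in the polynomial $\varphi$ of Lemma~\ref{lem:perturb}(ii). Take logarithmic derivatives in $\Delta\equiv\sigma\varphi\pmod{z^{r+1}}$. As $r\le n$, the induction hypothesis gives
\begin{equation}\label{eq:logder}
\frac{\sigma'}{\sigma}-\Lambda\equiv\sum_{\alpha\in Z_{K_0}}\frac{a(\alpha)-b(\alpha)}{z-\alpha}\pmod{z^r}.
\end{equation}
Multiplied by $\rho$, the right side becomes a polynomial of degree less than $r$. This polynomial must be $h$, so the right side of \eqref{eq:logder} equals $h/\rho$ exactly.

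In the partial fraction decomposition of $h/(\rho_0\rho_1)$, the part with denominator $\rho_0$ is $h_0/\rho_0$. Since $b(\alpha)=0$ outside $Z_K$, we get
\[
\frac{h_0}{\rho_0}=\sum_{\alpha\in Z_{K_0}\setminus Z_K}\frac{a(\alpha)}{z-\alpha}.
\]
The update therefore preserves the statement.
\end{proof}

When the loop ends, $\Lambda\equiv\Delta'/\Delta\pmod{z^n}$. The coefficients of $\Delta$ then satisfy $j\Delta_j=\sum_{i<j}\Lambda_{j-1-i}\Delta_i$ for $1\le j\le n$. These equations determine $\Delta$, because $1,\dots,n$ are invertible in $F$.

\paragraph{Time and space complexity of \textsc{CharPoly}.}

\begin{lemma}\label{lem:rounds}
The loop ends after $R=O(\log n/\log\log n)$ rounds.
\end{lemma}

\begin{proof}
Let $r_i$ be the degree of $\rho$ after $i$ rounds. If a round has $K=n$, then $Z_K$ is empty. Otherwise $K\ge2n/r$, and \eqref{eq:sum} gives $|Z_K|\le r/2$. So $r_{i+1}\le r_i/2$, and the loop ends.

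For $1\le i<R$, round $i+1$ removes at least $r_i/2$ roots. Each of them survived round $i$ and so has $g(\alpha)>2n/r_{i-1}$. By \eqref{eq:sum},
\[
\sum_{i=1}^{R-1}\frac{r_i}{r_{i-1}}\le1 .
\]
The product of these ratios is $r_{R-1}/r_0\ge1/n$. For $R\ge2$, the AM--GM inequality gives $(R-1)^{R-1}\le n$.
\end{proof}

In every round, $N=n+K(r+1)\le5n$. So \textsc{Perturb} takes $O(n)$ products, $O(n\mul(n))$ operations and $O(n)$ space. All other steps take $O(n^2)$ operations and $O(n)$ space with classical polynomial arithmetic. Only $\rho$ and $\Lambda$ are kept between rounds. Multiplying the time by $R$ gives the stated bounds.

\paragraph{Success probability of \textsc{CharPoly}.}
A union bound gives failure probability $O(n^2\log n/|S|)\le n^{-c}$. This proves the first part of Theorem~\ref{thm:char}.

\subsection{Arbitrary Finite Fields}

Let $F=\F_q$. We compute $\den(\I-z\A)\in F[z]$, using an extension field for the random choices, and factor it over $F$. It remains to find the multiplicity in $\Delta$ of each irreducible factor.

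Choose primes $\ell=O(\log n)$ that do not divide $q$ and whose product exceeds $n$. By the Chinese Remainder Theorem, it suffices to find the multiplicities modulo each $\ell$.

Fix $\ell$ and put $c'=c+4$. Let $L$ be an extension of $F$ of degree $O(\log n)$, with the degree divisible by $\ell-1$ and $|L|\ge n^{c'}$. Then $\ell$ divides $|L|-1$, and random sampling finds an element $\zeta\in L$ of order $\ell$. Define a homomorphism $\ind:L^\times\to\F_\ell$ by
\[
y^{(|L|-1)/\ell}=\zeta^{\ind(y)} .
\]
It can be evaluated with $\Ot(\log q)$ operations.

Split each factor further into irreducible polynomials $f$ over $L$, normalized by $f(0)=1$. Then $\Delta=\prod_f f^{a_f}$. Finite fields are perfect, so $a_f$ is also the multiplicity of the factor over $F$ from which $f$ came.

\paragraph{One round.}
We work over $L$ with $S=L$, using the same values of $r$ and $K$ as in Algorithm~\ref{alg:char}. At the start of a round, let $\mathcal F$ be the set of factors whose roots lie in $Z_{K_0}$. Their total degree is $r$, and $a_f\bmod\ell$ is known for all $f\notin\mathcal F$. Let $P=\prod_{f\notin\mathcal F}f^{\,a_f\bmod\ell}$.

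Put $t=2r+2\lceil c'\log_2n\rceil$ and draw $\beta_1,\dots,\beta_t\in L$ independently. Except with probability $tn/|L|$, none is a root of $\Delta$. Compute
\[
\sigma=\textsc{Perturb}\Bigl(\A,\;K,\;z\prod_{j=1}^t(z-\beta_j)\Bigr).
\]
In Lemma~\ref{lem:perturb}(ii) we have $\varphi=\prod_{f\in\mathcal F}f^{b_f}$, and $\sigma(\beta_j)\varphi(\beta_j)=\Delta(\beta_j)\ne0$. Therefore, in $\F_\ell$,
\begin{equation}\label{eq:index}
\sum_{f\in\mathcal F}(a_f-b_f)\ind f(\beta_j)=\ind\sigma(\beta_j)-\ind P(\beta_j)\qquad(1\le j\le t).
\end{equation}
We solve this system for the values $a_f-b_f$. By Lemma~\ref{lem:perturb}, a factor $f\in\mathcal F$ that does not divide $\sigma$ has $b_f=0$, so we learn $a_f\bmod\ell$. The factors that divide $\sigma$ are exactly those with roots in $Z_K$. They pass to the next round.

\begin{lemma}
Except with probability $O(tn/|L|+n^{-c'})$, system \eqref{eq:index} has a unique solution, and we can find it with $\Ot(n^2\log q)$ operations and $\Ot(n)$ space.
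\end{lemma}

\begin{proof}
Let $\CC=(\ind f(\beta_j))_{j,f}$ and $k=|\mathcal F|\le r$. For $\xx\in\{0,\dots,\ell-1\}^{\mathcal F}$, put $h_\xx=\prod_f f^{x_f}$. Then
\begin{equation}\label{eq:apply}
(\CC\xx)_j=\ind h_\xx(\beta_j).
\end{equation}
If $\xx\ne\mathbf0$, then $h_\xx$ is not a constant multiple of an $\ell$-th power. Average over the $\ell$ characters of order dividing $\ell$, and apply Fact~\ref{fact:weil} to the nontrivial ones. For uniform $\beta$, the value $h_\xx(\beta)$ is a nonzero $\ell$-th power with probability at most
\[
\frac1\ell+\frac{n}{\sqrt{|L|}}\le\ell^{-1/2}.
\]
Hence the probability that $\CC$ is defined and has a nonzero kernel vector is at most $\ell^{\,r-t/2}\le n^{-c'}$.

We never store $\CC$. To apply it, we use \eqref{eq:apply}: form $h_\xx$ with a product tree, evaluate it at all $\beta_j$ by fast multipoint evaluation, and apply $\ind$. Since $\deg h_\xx\le\ell n$, this takes $\Ot(n\log q)$ operations and $\Ot(n)$ space. The right side of \eqref{eq:index} is computed in the same way.

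Finally, pass to an extension of $\F_\ell$ of sufficiently large size $n^{O(1)}$. Apply Lemma~\ref{lem:proj} there, with $t$ in place of $n$ and $\PP=\CC^\top$. Except with probability $n^{-c'}$, the square matrix $\W_k^\top\D\CC$ is invertible. Multiply \eqref{eq:index} by $\W_k^\top\D$ and solve by Fact~\ref{fact:wied}. This needs $\Ot(n)$ products with $\CC$, and the unique solution is the one we seek.
\end{proof}

\paragraph{Time, space and success probability.}
There are $O(\log n)$ primes $\ell$, each with $O(\log n)$ rounds by Lemma~\ref{lem:rounds}. In each round, $N=n+K(t+1)=O(n\log n)$. Working in $L$ costs a polylogarithmic factor, and Fact~\ref{fact:factor} covers the factorizations. The totals are as stated in the second part of Theorem~\ref{thm:char}. The failure probability is $\Ot(n^{2-c'})\le n^{-c}$. This completes the proof of the theorem.

\section{Linear Systems and Smith Forms Modulo $m$}\label{sec:mod}

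\begin{theorem}\label{thm:mod}
Fix $c>0$. Let $m\ge2$, and let $\A\in\Z^{n\times n}$ and $\bb\in\Z^n$ have entries in $[0,m)$. Each of the following can be done with probability at least $1-n^{-c}$ in $O(n\log(nm))$ bits of space.
\begin{enumerate}
\item Find $\xx$ with $\A\xx\equiv\bb\pmod m$, or report that none exists, in $\Ot(n\cdot\nnz\cdot\log m)$ bit operations.
\item Given that $m=p^e$ with $p$ prime, find the Smith form of $\A$ over $\Z/m\Z$ in $\Ot(n\cdot\nnz\cdot e^2\log p)$ bit operations.
\end{enumerate}
\end{theorem}

\subsection{A Random Integer Lift}

Put $H=(nm)^{10}$, and let $Q$ be coprime to $m$ with $H<Q\le3H$. Choose a Toeplitz matrix $\TT$ and vectors $\dd,\uu,\vv$ of length $n$, with all $5n-1$ parameters independent and uniform in $\{0,\dots,H-1\}$. Define
\begin{equation}\label{eq:M}
\E=\TT+\diag(\dd)+\uu\vv^\top,\qquad \M=Q\A+m\I+mQ\E .
\end{equation}
Then
\[
\M\equiv Q\A\pmod m,\qquad \M\equiv m\I\pmod Q .
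\]
In particular $\det\M\equiv m^n\pmod Q$, so $\det\M$ is nonzero and coprime to $Q$. The entries of $\M$ lie in $[0,Q^4]$, so its minors have absolute value at most $Q^{5n}$.

A Toeplitz product reduces to one long integer multiplication. We can therefore apply $\M$ to a vector with entries in $[0,Q)$ using $\Ot(\nnz\cdot\log m)$ bit operations and $O(n\log(nm))$ bits of space.

For a prime $\ell\nmid Q$, let $\ell^a$ be the exact power of $\ell$ dividing $m$, where $a=0$ is allowed. Let $\nu_\ell$ be the number of invariant factors of $\M$ divisible by $\ell^{a+1}$.

\begin{lemma}\label{lem:local}
There are $k\ge0$ and matrices $\CC\in\F_\ell^{k\times k}$, $\Y\in\F_\ell^{k\times n}$ and $\ZZ\in\F_\ell^{n\times k}$, not depending on $\E$, such that $\Y$ and $\ZZ$ have rank $k$ and $\nu_\ell$ is the corank of $\CC+\Y\E\ZZ$ over $\F_\ell$.
\end{lemma}

\begin{proof}
Work over the ring of rationals with denominator prime to $\ell$. The Smith form gives invertible matrices $\PP_1,\PP_2$ with
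\[
\PP_1(Q\A+m\I)\PP_2=\diag(\GG,\ell^a\CC).
\]
Here $\GG$ is diagonal, possibly empty, and its diagonal entries have valuation less than $a$. Put $\FF=(mQ/\ell^a)\PP_1\E\PP_2$, where the scalar is a unit. Then
\[
\PP_1\M\PP_2=\begin{pmatrix}\GG+\ell^a\FF_{11}&\ell^a\FF_{12}\\ \ell^a\FF_{21}&\ell^a(\CC+\FF_{22})\end{pmatrix}.
\]
We have $\ell^a\GG^{-1}\equiv0\pmod\ell$. So the first block $\GG_1=\GG(\I+\ell^a\GG^{-1}\FF_{11})$ is equivalent to $\GG$, and $\ell^a\GG_1^{-1}\equiv0\pmod\ell$. Eliminating the off-diagonal blocks therefore uses only multipliers in the ring. It leaves the second block
\[
\ell^a\bigl(\CC+\FF_{22}-\FF_{21}(\ell^a\GG_1^{-1})\FF_{12}\bigr).
\]
Hence $\nu_\ell$ is the corank of $\CC+\FF_{22}$ modulo $\ell$. Take $\Y$ to be the last $k$ rows of $(mQ/\ell^a)\PP_1$ and $\ZZ$ the last $k$ columns of $\PP_2$, where $k$ is the size of $\CC$.
\end{proof}

\begin{lemma}\label{lem:prob}
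The matrix $\M$ has the following properties.
\begin{enumerate}
\item[(i)] All invariant factors other than the largest divide $m$, except with probability at most $0.01+1.01\sum_{\ell\nmid Q}1/(\ell^2-1)$. The sum is over primes.
\item[(ii)] With probability $\Omega(1/(\log\log(nm))^2)$, the entries of $m\M^{-1}$ have denominators coprime to $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\ell\nmid Q$ and a nonzero $\xx\in\F_\ell^n$. The linear map $\TT\mapsto\TT\xx$ from Toeplitz matrices to $\F_\ell^n$ is onto. Indeed, write $\TT_{ij}=t_{i-j}$ and let $x_j$ be the first nonzero coordinate. Then $(\TT\xx)_i$ is $t_{i-j}x_j$ plus terms involving parameters of smaller index.

Suppose that $\TT$ is uniform modulo $\ell$, and let $\CC_1$ be any fixed $k\times k$ matrix. Each nonzero vector of $\F_\ell^k$ lies in the kernel of $\CC_1+\Y\TT\ZZ$ with probability $\ell^{-k}$. The expected number of nonzero kernel vectors is thus less than $1$, and Markov's inequality gives
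\begin{equation}\label{eq:markov}
\Pr[\operatorname{corank}(\CC_1+\Y\TT\ZZ)\ge2]\le\frac1{\ell^2-1}.
\end{equation}

(i) It suffices to show that $\nu_\ell\le1$ for all $\ell\nmid Q$. For $\ell\le\sqrt H$, condition on $\dd,\uu,\vv$. Each value of $\TT\bmod\ell$ has at most $(1+\ell/H)^{2n}\le1.01$ times its uniform probability. By Lemma~\ref{lem:local} and \eqref{eq:markov}, $\Pr[\nu_\ell\ge2]\le1.01/(\ell^2-1)$.

Let $\mathcal P$ be the set of primes $\ell>\sqrt H$ with $\ell\nmid Q$. They do not divide $m$, so $\nu_\ell$ is the corank of $\M$ modulo $\ell$. Condition on $\TT,\uu,\vv$ and replace $\dd$ by variables $X$. The coefficient of $X_1\cdots X_n$ in the determinant is $(mQ)^n$, so the corank over $\F_\ell(X)$ is zero. Apply Lemma~\ref{lem:spec} with $K=n$, $N=5n\log_2Q$ and $\eta=2/\sqrt H$. We get $\nu_\ell\le1$ for all $\ell\in\mathcal P$, except with probability $20n^2\log_2Q/\sqrt H\le0.01$.

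(ii) It suffices to show that $\nu_\ell=0$ for all $\ell\mid m$. Since $m\mid H$, the parameters are uniform modulo each such $\ell$, and independent across these primes. By \eqref{eq:markov}, the matrix $\CC_2=\CC+\Y(\TT+\diag(\dd))\ZZ$ has corank at most $1$ with probability at least $1-1/(\ell^2-1)$.

To $\CC_2$ we add the product of the independent uniform vectors $\Y\uu$ and $\vv^\top\ZZ$. If $\CC_2$ has corank $1$, the sum is invertible when these vectors avoid its column space and row space. This has probability $(1-1/\ell)^2$. If $\CC_2$ is invertible, the sum is singular only when $\vv^\top\ZZ\CC_2^{-1}\Y\uu=-1$, which has probability at most $1/\ell$. The overall probability is therefore at least
\[
\prod_{\ell\mid m}\Bigl(1-\frac1{\ell^2-1}\Bigr)\Bigl(1-\frac1\ell\Bigr)^2 .
\]
The claim follows from the standard bound $\prod_{\ell\mid m}(1-1/\ell)=\Omega(1/\log\log(nm))$.
\end{proof}

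\subsection{Lifting in Linear Space}

The next lemma is the lifting of~\cite{LNY25}, with two changes. As in~\cite{Kel26}, the solve modulo the base is trivial. Also, the digits are accumulated modulo $m$ rather than in floating point.

\begin{lemma}\label{lem:lift}
Let $\M$ be as in \eqref{eq:M}, and let $\bb$ have entries in $[0,m)$. Let $s$ be the least common denominator of $\M^{-1}\bb$. With probability at least $0.99$, we can compute $s$, the vector $(s\M^{-1}\bb)\bmod m$, and $\den(\M)$. This takes $\Ot(n\cdot\nnz\cdot\log m)$ bit operations and $O(n\log(nm))$ bits of space.
\end{lemma}

\begin{proof}
Let $\lambda=\sum_i\lambda_iQ^i$ be a positive integer written in base $Q$. Starting from $\rr_0=\mathbf0$, compute
\[
\yy_i=m^{-1}(\rr_i+\lambda_i\bb)\bmod Q,\qquad
\rr_{i+1}=\frac{\rr_i+\lambda_i\bb-\M\yy_i}{Q}.
\]
The division is exact because $\M\equiv m\I\pmod Q$. Telescoping gives $\M\sum_{i<j}\yy_iQ^i\equiv\lambda\bb\pmod{Q^j}$, so the $\yy_i$ are the $Q$-adic digits of $\lambda\M^{-1}\bb$. By induction, $\|\rr_i\|_\infty\le Q+nQ^4$. We keep only the current $\rr_i$ and $\yy_i$, and stop at $i=J:=12n$.

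To find $s$, take $\lambda=1$, choose $\hh\in\{0,1\}^n$ uniformly, and accumulate $\sum_{i<J}(\hh^\top\yy_i)Q^i$. The fraction $\hh^\top\M^{-1}\bb$ has numerator at most $Q^{6n}$ in absolute value and denominator at most $Q^{5n}$. Rational reconstruction therefore recovers it. Its denominator divides $s$.

For a prime $\ell\mid s$, the integer vector $s\M^{-1}\bb$ is nonzero modulo $\ell$. So, with probability at least $1/2$, the recovered denominator contains the full power of $\ell$ in $s$. There are $O(n\log Q)$ such primes. A running least common multiple over $O(\log(n\log Q))$ trials thus equals $s$ with probability at least $0.995$. The same procedure with a fresh uniform $\bb\in\{0,1\}^n$ in each trial finds $\den(\M)$, with $1/4$ in place of $1/2$.

Finally take $\lambda=s$. The vector $\yy=s\M^{-1}\bb$ is integral and satisfies $\|\yy\|_\infty<Q^J$. A coordinate of $\yy_J$ is $0$ if that coordinate of $\yy$ is nonnegative, and is $Q-1$ otherwise. Hence
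\[
\yy=\sum_{i<J}\yy_iQ^i-Q^J\cdot\frac{\yy_J}{Q-1},
\]
and we accumulate this sum modulo $m$ as the digits arrive.

Each pass makes $O(n)$ products with $\M$. It stores $O(1)$ vectors with $O(\log Q)$-bit entries and $O(1)$ integers of $O(n\log Q)$ bits.
\end{proof}

\subsection{Linear System Solving}

\begin{proof}[Proof of Theorem~\ref{thm:mod}, part 1]
Take $Q=H+1$. In one trial, we sample $\M$ and use Lemma~\ref{lem:lift} to compute $s$ and $\yy=(s\M^{-1}\bb)\bmod m$. If $\gcd(s,m)=1$, we put $\xx=Qs^{-1}\yy\bmod m$. We return $\xx$ if it satisfies $\A\xx\equiv\bb\pmod m$. After $O(\log n\,(\log\log(nm))^2)$ unsuccessful trials, we report that there is no solution.

A returned vector is always a solution. Conversely, suppose that $\A\xx_0\equiv\bb\pmod m$. Then $Q\bb=\M\xx_0+m\cc$ for an integer vector $\cc$, and so
\[
Q\M^{-1}\bb=\xx_0+m\M^{-1}\cc .
\]
In the event of Lemma~\ref{lem:prob}(ii), it follows that $s$ is coprime to $m$. Moreover $Q\A\yy\equiv\M\yy\equiv s\bb\pmod m$, so $\xx$ passes the check. Each trial therefore succeeds with probability $\Omega(1/(\log\log(nm))^2)$. The trials run one after another in the same space.
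\end{proof}

\subsection{Computing the Smith Form}

Let the Smith form of $\A$ over $\Z/p^e\Z$ be $\diag(p^{e_1},\dots,p^{e_n})$ with $0\le e_i\le e$. For $j\le e$, define $\kappa_j=\sum_i\min\{j,e_i\}$. Then $\A\xx\equiv\mathbf0\pmod{p^j}$ has exactly $p^{\kappa_j}$ solutions.

\begin{algorithm}[ht]
\caption{\textsc{KernelSize}}\label{alg:ker}
\KwIn{A prime power $m=p^e$ and a matrix $\A$ with entries in $[0,m)$}
\KwOut{$\kappa_e$, with probability at least $0.51$}
$\ell_0\gets3$ if $p=2$, and $\ell_0\gets2$ otherwise\;
$Q\gets$ the least power of $\ell_0$ above $H$\;
$Q_0\gets$ the least power of $\ell_0$ above $p^2en$\;
Sample $\M$ as in \eqref{eq:M} and compute $s\gets\den(\M)$\;
Find $k\in\{0,\dots,en\}$ with $s^2p^{2k}\equiv m^{2n}\pmod{Q_0}$, and fail if there is none\;
\Return $k+\log_p\gcd(s,m)$\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:mod}, part 2]
\textbf{Correctness of \textsc{KernelSize}.}
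Suppose that $s$ is computed correctly and that the invariant factors $s_1,\dots,s_{n-1}$ of $\M$ divide $m$. Their product is $p^k$ for some $k\le en$, and $|\det\M|=sp^k$. We have $\det\M\equiv m^n\pmod Q$ and $Q_0\mid Q$. So this $k$ satisfies the congruence in Algorithm~\ref{alg:ker}.

No other value does. Otherwise, as $s$ and $p$ are units modulo $Q_0$, we would have $Q_0\mid p^{2j}-1$ for some $0<j\le en$. By the lifting-the-exponent lemma, $p^{2j}-1$ and $(p^2-1)j$ contain the same power of $\ell_0$. This is impossible, since $(p^2-1)j<Q_0$.

Finally, $\M\equiv Q\A\pmod m$ and $Q$ is a unit modulo $m$. Hence
\[
p^{\kappa_e}=\prod_{i=1}^n\gcd(s_i,m)=p^k\gcd(s,m),
\]
and the output is correct.

\textbf{Success probability.}
The sum of $1/(\ell^2-1)$ over odd primes is at most $\sum_{j\ge1}1/(4j(j+1))=1/4$. Over primes other than $3$, it is at most $1/3+1/4-1/8=11/24$. By Lemmas~\ref{lem:prob}(i) and~\ref{lem:lift}, one run fails with probability at most $0.02+1.01\cdot11/24<0.49$. A majority vote over $O(\log(ne))$ runs reduces this to $n^{-c}/e$.

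\textbf{Time and space complexity.}
The search for $k$ takes $en$ multiplications modulo $Q_0$, which is $\Ot(n\log m)$ bit operations. The cost of a run is thus dominated by Lemma~\ref{lem:lift}. We compute $\kappa_j$ in this way for $j=1,\dots,e$, reducing the entries of $\A$ modulo $p^j$ as they are read. Since $\kappa_j-\kappa_{j-1}$ is the number of indices $i$ with $e_i\ge j$, these values determine the Smith form. The total time is $\Ot(n\cdot\nnz\cdot e^2\log p)$. The $n$ exponents $e_i$ are updated after each $j$ and fit in the stated space.
\end{proof}

\paragraph{Remarks.}
The lifting needs products with an integer representative of $\A$, computed exactly over $\Z$. A sparse matrix provides them. An oracle that returns only $\A\vv\bmod m$ does not, and we claim nothing in that model.

\section{Applications}\label{sec:app}

\subsection{Eigenvalue Multiplicities}

\begin{corollary}
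Let $\A\in\Z^{n\times n}$ have entries of absolute value at most $U=n^{O(1)}$. With high probability, one can find for every $j$ the number of distinct complex eigenvalues of algebraic multiplicity $j$, using $\Ot(n\cdot\nnz)$ bit operations and $O(n\log n)$ bits of space.
\end{corollary}

\begin{proof}
Write $\det(x\I-\A)=\prod_jP_j^{\,j}$, where the $P_j\in\Z[x]$ are monic, squarefree and pairwise coprime. We want their degrees. All eigenvalues have absolute value at most $nU$. So the discriminant of $\prod_jP_j$ is a nonzero integer of absolute value at most $(2nU)^{n^2}$. With high probability, a random prime $p>n$ from a large enough polynomial range does not divide it. The squarefree decomposition modulo $p$ then has the same degrees. We compute it from the output of Theorem~\ref{thm:char}.
\end{proof}

\subsection{Torsion in Homology}

\begin{corollary}
Consider a simplicial complex of bounded dimension with $n$ simplices, and a prime power $p^e$. With high probability, one can find the number of cyclic summands of each order $p,\dots,p^{e-1}$ in the primary decomposition of each integral homology group. This takes $\Ot(n^2e^2\log p)$ bit operations and $O(n\log(np^e))$ bits of space.
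\end{corollary}

\begin{proof}
The torsion of the $k$-th homology group is the torsion of the cokernel of the boundary matrix $\partial_{k+1}$. This matrix has $O(n)$ nonzero entries. Apply Theorem~\ref{thm:mod} to it.
\end{proof}

\section{Conclusion and Discussion}

Characteristic polynomials and local Smith forms of sparse matrices can be computed at nearly the cost of Wiedemann's algorithm. In both cases, streamed lifting gives the denominator of a perturbed matrix, and a congruence for its determinant gives the missing multiplicities.

Several questions remain. We do not know how to reduce the number of products in Theorem~\ref{thm:char} to $O(n)$, or how to treat infinite fields of small characteristic. Our algorithm finds algebraic multiplicities but not the sizes of the Jordan blocks, so computing the Frobenius form at the same cost is open. The analogous question modulo $p^e$ is whether all of $\kappa_1,\dots,\kappa_e$ can be found for the price of one, which would remove a factor $e$ from Theorem~\ref{thm:mod}.

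\begin{thebibliography}{99}

\bibitem{ABM99} J.~Abbott, M.~Bronstein, and T.~Mulders. Fast deterministic computation of determinants of dense matrices. In \emph{ISSAC}, 1999.

\bibitem{ABZ26} A.~Amanov, M.~van den Berg, and J.~Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem{CK91} D.~G. Cantor and E.~Kaltofen. On fast multiplication of polynomials over arbitrary algebras. \emph{Acta Informatica}, 28, 1991.

\bibitem{CEK02} L.~Chen, W.~Eberly, E.~Kaltofen, B.~D. Saunders, W.~J. Turner, and G.~Villard. Efficient matrix preconditioners for black box linear algebra. \emph{Linear Algebra Appl.}, 343--344, 2002.

\bibitem{Dix82} J.~D. Dixon. Exact solution of linear equations using $p$-adic expansions. \emph{Numer. Math.}, 40, 1982.

\bibitem{DPS09} J.-G. Dumas, C.~Pernet, and B.~D. Saunders. On finding multiplicities of characteristic polynomial factors of black-box matrices. In \emph{ISSAC}, 2009.

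\bibitem{DSV01} J.-G. Dumas, B.~D. Saunders, and G.~Villard. On efficient sparse integer matrix Smith normal form computations. \emph{J. Symbolic Comput.}, 32, 2001.

\bibitem{Ebe00} W.~Eberly. Black box Frobenius decompositions over small fields. In \emph{ISSAC}, 2000.

\bibitem{EGV00} W.~Eberly, M.~Giesbrecht, and G.~Villard. On computing the determinant and Smith form of an integer matrix. In \emph{FOCS}, 2000.

\bibitem{EGNS12} M.~Elsheikh, M.~Giesbrecht, A.~Novocin, and B.~D. Saunders. Fast computation of Smith forms of sparse matrices over local rings. In \emph{ISSAC}, 2012.

\bibitem{GG13} J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, third edition, 2013.

\bibitem{Gie97} M.~Giesbrecht. Efficient parallel solution of sparse systems of linear Diophantine equations. In \emph{PASCO}, 1997.

\bibitem{Gie01} M.~Giesbrecht. Fast computation of the Smith form of a sparse integer matrix. \emph{Comput. Complexity}, 10, 2001.

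\bibitem{Gie26} M.~Giesbrecht. Computing Smith forms modulo $p^2$ of sparse matrices faster than matrix multiplication. arXiv:2607.05800, 2026.

\bibitem{Kal00} E.~Kaltofen. Challenges of symbolic computation: my favorite open problems. \emph{J. Symbolic Comput.}, 29:891--919, 2000.

\bibitem{KS91} E.~Kaltofen and B.~D. Saunders. On Wiedemann's method of solving sparse linear systems. In \emph{AAECC}, 1991.

\bibitem{KV04} E.~Kaltofen and G.~Villard. On the complexity of computing determinants. \emph{Comput. Complexity}, 13, 2004.

\bibitem{Kel26} J.~A. Kelner. Solving linear systems in $\Ot(mn\log\frac{\kappa}{\epsilon})$ bit operations. arXiv:2609.38101, 2026.

\bibitem{LN97} R.~Lidl and H.~Niederreiter. \emph{Finite Fields}. Cambridge University Press, second edition, 1997.

\bibitem{LNY25} Y.~Liu, H.-A. Nguyen, and J.~Yang. Numerical linear algebra in linear space. arXiv preprint, July 2025.

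\bibitem{NP21} V.~Neiger and C.~Pernet. Deterministic computation of the characteristic polynomial in the time of matrix multiplication. \emph{J. Complexity}, 67, 2021.

\bibitem{Ope26} OpenAI. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, github.com/openai/math, October 2026.

\bibitem{Poo03} B.~Poonen. Squarefree values of multivariable polynomials. \emph{Duke Math. J.}, 118, 2003.

\bibitem{Vil00} G.~Villard. Computing the Frobenius normal form of a sparse matrix. In \emph{CASC}, 2000.

\bibitem{Vil23} G.~Villard. Elimination ideal and bivariate resultant over finite fields. arXiv:2302.08891, 2023.

\bibitem{Wie86} D.~H. Wiedemann. Solving sparse linear equations over finite fields. \emph{IEEE Trans. Inform. Theory}, 32, 1986.

\end{thebibliography}

\end{document}
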